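\documentclass[11pt]{article}
\usepackage{times,fullpage,amssymb,amsmath,amsthm,hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{claim}[lemma]{Claim}
\newtheorem{definition}{Definition}
\newcommand{\tO}{\tilde O}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\hi}{\mathrm{hi}}

\title{Subquadratic Strongly Polynomial Work-Span Tradeoffs for\\ Directed Single Source Shortest Paths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized parallel algorithm for single-source shortest paths (SSSP) on directed graphs with nonnegative real weights. For any $\alpha\in[0,1]$, it has work $m(n^2/m)^{(1-\alpha)^2}n^{o(1)}$ and span $(n^2/m)^{\alpha^2}n^{o(1)}$. In particular, span $n^{1+o(1)}/t$ costs at most $(m+nt)n^{o(1)}$ work, compared with $(m+nt^2)n^{o(1)}$ in [Hair, Li, Li, and Zhang '26]. On sparse graphs, span $n^{1/4+o(1)}$ costs $n^{5/4+o(1)}$ work, which improves the published tradeoffs even for \emph{integer} weights.
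\end{abstract}

\section{Introduction}

We study parallel shortest paths in a directed graph whose edge weights are nonnegative \emph{reals} that may only be added and compared. The \emph{work} of an algorithm is its total number of operations, and its \emph{span} is its parallel running time. Hair, Li, Li, and Zhang~\cite{HLLZ} recently obtained span $\tO(n/t)$ with $(m+nt^2)n^{o(1)}$ work, for any $t\in[1,n]$. Their tradeoff joins Dijkstra's algorithm to repeated squaring and matches the undirected bound of Shi and Spencer~\cite{SS}. Table~\ref{tab} lists further results.

We show that much less work suffices.

\begin{theorem}[Informal version of Theorem~\ref{thm:final}]\label{thm:intro}
For any $\alpha\in[0,1]$, a randomized parallel algorithm computes single-source shortest paths in directed graphs with $n$ vertices, $m\ge n$ edges, and nonnegative real weights, using
\[
m\,(n^2/m)^{(1-\alpha)^2}\,n^{o(1)}\ \text{ work}\qquad\text{and}\qquad (n^2/m)^{\alpha^2}\,n^{o(1)}\ \text{ span}.
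\]
\end{theorem}

Taking $\alpha=1$, with $\max\{m,nt\}$ as the bound on the number of edges, gives span $n^{1+o(1)}/t$ with $(m+nt)n^{o(1)}$ work. This is a polynomial improvement on~\cite{HLLZ} whenever their work is polynomially above $m$. The gain is largest on sparse graphs. If $m=O(n)$, then up to $n^{o(1)}$ factors we obtain work $n^{1+w}$ and span $n^y$ whenever
\[
\sqrt w+\sqrt y=1 .
\]
For span $n^{1/2}$, the work drops from $n^2$ to $n^{5/2-\sqrt2}<n^{1.086}$. For span $n^{1/4}$, it drops from $n^{5/2}$ to $n^{5/4}$.

The result has two limitations. Unlike the algorithm of~\cite{HLLZ}, ours is randomized. Also, the natural target is $m^{1+o(1)}$ work and $n^{1/2+o(1)}$ span at every density, as is known for integer weights. We reach it for $m\ge n^{3/2}$, but on sparse graphs we miss it by a factor of about $n^{0.086}$ in the work.

\begin{table}[ht]
\centering\small
\def\arraystretch{1.35}
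\begin{tabular}{|c|c|c|c|}
\hline
\textbf{Algorithm}&\textbf{Work}&\textbf{Span}&\textbf{Restrictions}\\\hline
Spencer~\cite{Spe}&$\tO(n^2t)$&$\tO(n/t)$&---\\\hline
Shi and Spencer~\cite{SS}&$\tO(m+nt^2)$&$\tO(n/t)$&undirected\\\hline
Karczmarz et al.~\cite{KNS}&$\tO(m+n^{9/5}t^{17/5})$&$\tO(n/t)$&$t\le n^{1/17}$\\\hline
Hair et al.~\cite{HLLZ}&$(m+nt^2)n^{o(1)}$&$\tO(n/t)$&---\\\hline
Lifshitz~\cite{Lif}&$\tO(mn)$&$\tO(1)$&---\\\hline
Hoppenworth et al.~\cite{HLMT}&$\tO(m+nt^{\omega-1})$&$(n/t)^{1/2}n^{o(1)}$&integer, randomized\\\hline
\textbf{This work}&$m(n^2/m)^{(1-\alpha)^2}n^{o(1)}$&$(n^2/m)^{\alpha^2}n^{o(1)}$&randomized\\\hline
\end{tabular}
\caption{Parallel SSSP with nonnegative weights. Here $t\in[1,n]$, $\alpha\in[0,1]$, and $\omega$ is the matrix multiplication exponent. Integer weights are polynomially bounded.}\label{tab}
\end{table}

\subsection{Techniques}

The algorithm cuts the graph into parts and sweeps through them in order. Before the sweep, it preprocesses all parts in parallel so that each can be crossed quickly.

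\paragraph{Landmark tables.}
Suppose we know the distances to and from $\lambda$ random \emph{landmarks} of an $N$-vertex graph. As in the $A^*$ heuristic of Goldberg and Harrelson~\cite{GH}, they bound the answer to any later search from above and below. We show that the remaining uncertainty is resolved by a few batches of independent searches, of total size $\tO(N)$ and typical size $N/\lambda$. Each vertex has thresholds that balance the vertices it could improve against those that could improve it. Such thresholds appear in sequential algorithms for negative weights~\cite{LLRZ}, following Fineman's betweenness reduction~\cite{Fin24}. A shortest path crosses each of our thresholds only once, as in the pivot arguments of~\cite{Fin18,JLS}. We find the small searches by a variant of Cohen's min-hashing~\cite{Coh}.

\paragraph{Paying in work or in span.}
Cut a DAG into $B$ consecutive parts and give each part $\lambda$ landmarks. Both building the tables and performing the sweep reduce, essentially, to instances of size $N/(B\lambda)$. The tables cost a factor $\lambda$ in work but nothing in span. The sweep costs a factor $B$ in span but nothing in work. No recursive call pays both factors, so each call can retune $B$ and $\lambda$ to its remaining budget. The resulting recurrence solves to $\sqrt w+\sqrt y=1$.

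\paragraph{Cycles.}
In a general graph, the order of the sweep is not known in advance. We preprocess intervals of Tarjan's hierarchy of strong components~\cite{Tar} and order them during the sweep by rounded distances, in the spirit of Thorup's component hierarchy~\cite{Tho}. Rounded distances are an integer problem. We reduce that problem to DAGs by adapting the DAG projections of Haeupler, Jiang, and Saranurak~\cite{HJS}.

\subsection{Related Work}

For polynomially bounded integer weights, $\tO(m)$ work and $n^{1/2+o(1)}$ span are achievable~\cite{CF,RHM}. Ashvinkumar, Bernstein, Probst Gutenberg, and Saranurak~\cite{ABPS} reduced the span on non-sparse graphs. Hoppenworth, Li, Mahabadi, and Tarnawski~\cite{HLMT} improved their tradeoff using implicit hopsets made of small vertex blocks, which resemble our regions. For span $n^y$ on sparse graphs, the work in~\cite{HLMT} is at least $n^{2-2y}$, even if $\omega=2$. Ours is polynomially smaller for every $0<y<4/9$.

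For real weights, Lifshitz~\cite{Lif} computes all-pairs distances with $\tO(mn)$ work and polylogarithmic span. When $m=O(n)$, this gives the endpoint $\alpha=0$ of Theorem~\ref{thm:intro}.

\section{Preliminaries}

All graphs are simple and directed, with nonnegative weights $w$. We write $d_G$ for distance and $G[Y]$ for an induced subgraph. An \emph{ordered DAG} is a DAG given with a topological order. The number of vertices of the original graph is $n$, and $q=\lceil\log_2n\rceil$. Subproblems have $N\le n$ vertices and $M$ edges. The notation $\tO(\cdot)$ hides factors polylogarithmic in $n$, whose exponent may depend on a constant $\epsilon$. \emph{With high probability} (w.h.p.) means with probability $1-n^{-c}$, for a constant $c$ of our choice. We make polynomially many subroutine calls, so we may assume that all succeed.

Differences of reals are stored as pairs, and scaling by a power of two is done by repeated addition. Thus additions and comparisons suffice throughout.

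\paragraph{Instances and labels.}
An \emph{instance} $(G,x)$ assigns each vertex an input $x(v)\in\mathbb R\cup\{\infty\}$. Solving it means computing
\[
\delta(v)=\min_u\bigl(x(u)+d_G(u,v)\bigr)
\]
for every $v$, together with a minimizing $u$, called a \emph{witness}. We may assume that the inputs are finite. To do so, replace $\infty$ by a number that exceeds every finite input by more than the total edge weight, and report $\infty$ wherever the witness had its input replaced.

Our algorithms maintain \emph{labels} $\ell(v)\ge\delta(v)$. Every finite label is $x(u)$ plus the length of a walk from $u$, and it is stored with its witness $u$. To \emph{relax} a set $Y$ is to scan the edges entering $Y$, lowering the labels of their heads, and then solve the instance $(G[Y],\ell)$. Starting from smaller labels, or relaxing a larger set, can only give smaller labels.

A function $\phi$ is \emph{feasible} if $\phi(v)\le\phi(u)+w(u,v)$ for every edge. Shifts, minima, and maxima of feasible functions are feasible.

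\begin{definition}[$\lambda$-Batch]\normalfont
A \emph{$\lambda$-batch} on an $N$-vertex graph $H$ is a collection of instances, solved in parallel, on subgraphs $H[C]$ or their reversals. It must satisfy the following.
\begin{enumerate}
\item \textbf{Congestion.} Every vertex lies in $\tO(1)$ of the sets $C$.
\item \textbf{Size Bound.} $\sum_C|C|^2=\tO(N^2/\lambda)$.
\end{enumerate}
\end{definition}

\paragraph{Tools.}
Fix a real function $F$ on $N$ vertices, and let $Q$ be a list of $k$ independent uniform vertices. Then w.h.p.
\begin{equation}\label{eq:sample}
\bigl|\{v:F(v)<\min_{p\in Q}F(p)\}\bigr|=O(Nq/k),
\end{equation}
because $Q$ hits the $O(Nq/k)$ vertices of smallest value.

An \emph{integer call} on a graph with $N$ vertices and $M$ edges is an exact SSSP computation with polynomially bounded nonnegative integer weights, on $O(N)$ vertices and $O(N+M)$ edges. We use three known reductions. Each has near-linear work and polylogarithmic span per call, outside the calls themselves.

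\begin{lemma}\label{lem:known}
\begin{enumerate}
\item \emph{(Gabow~\cite{Gab}.)} SSSP with nonnegative $b$-bit integer weights reduces to $O(b)$ integer calls, if arithmetic on $b$-bit numbers is charged separately.
\item \emph{(Schudy~\cite{Sch}.)} The strong components and a topological order on them can be found w.h.p.\ with $\tO(1)$ reachability computations, and hence with $\tO(1)$ integer calls.
\item \emph{(Rozho\v n et al.~\cite{RHM}; see \cite[Lemma 37]{HLMT} for this form.)} For a constant $c>0$, an integer call reduces to $\tO(1)$ computations of $(1+c/\log N)$-approximate single-source distances. These are on graphs with $O(N)$ vertices, $O(N+M)$ edges, and positive polynomially bounded integer weights.
\end{enumerate}
\end{lemma}

\section{Covering a Slab by Regions}\label{sec:cover}

In this section and the next, $H$ is a graph with $N$ vertices and $M$ edges, and $d=d_H$. We first treat searches whose values are confined to a narrow range at each vertex.

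\begin{definition}[Slab]\normalfont
A \emph{slab} $(W,\lo,\hi)$ consists of a vertex set $W$ and two real functions on it. A pair $(u,v)\in W^2$ is \emph{related} if $\lo(u)+d(u,v)<\hi(v)$. The slab has \emph{out-width} $R$ if every $u$ is the first entry of at most $R$ related pairs. \emph{In-width} is defined by second entries.

A \emph{timed path} is a simple path with a number $z(v)$ at each vertex, such that $z(v)=z(u)+w(u,v)$ for each of its edges $(u,v)$. It \emph{lies in the slab} if each of its vertices is in $W$ and satisfies $\lo(v)<z(v)<\hi(v)$.
\end{definition}

Let $\mathcal C$ be a family of vertex sets, called \emph{regions}. A \emph{segment} is a single edge, or a path contained in one region. A \emph{round} solves $(H[C],\ell)$ for all $C\in\mathcal C$ in parallel and also scans every edge. Each vertex then takes the smallest label found for it. Thus one round carries a label across any segment.

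\begin{lemma}\label{lem:cover}
Given a slab $(W,\lo,\hi)$ of out-width $R$, or one of in-width $R$, we can construct a family $\mathcal C$ with the following properties.
\begin{enumerate}
\item \textbf{Size Bound.} Every region is a subset of $W$ with at most $R$ vertices.
\item \textbf{Congestion.} Every vertex lies in $\tO(1)$ regions.
\item \textbf{Covering.} Any fixed timed path lying in the slab is, w.h.p., a concatenation of $O(q)$ segments.
\end{enumerate}
The construction performs $\tO(1)$ rounds, on $H[W]$ or its reversal, with families satisfying the first two properties. It uses $\tO(N+M)$ further work and $\tO(1)$ further span.
\end{lemma}

\begin{proof}
Reversing the graph and passing to $(W,-\hi,-\lo)$ exchanges the two widths, so assume out-width $R$. Start with $\mathcal C=\emptyset$ and run $O(q)$ phases. In each phase, perform $O(q)$ independent trials for every $j\in\{1,\dots,q+2\}$. A trial is as follows.
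\begin{enumerate}
\item \textbf{Sampling.} Put each vertex of $W$ into a set $Q$ with probability $2^{-j}$. Label each $p\in Q$ with $\lo(p)$, and all other vertices with $\infty$.
\item \textbf{Search.} Perform $8q$ rounds on $H[W]$, using the regions from earlier phases.
\item \textbf{New Regions.} After each round, every vertex $v$ whose label is below $\hi(v)$ joins the set $C_p$, where $p$ is its current witness.
\end{enumerate}
At the end of the phase, add the nonempty sets $C_p$ of all its trials to $\mathcal C$.

If $v\in C_p$, then $(p,v)$ is related, so $|C_p|\le R$. A vertex joins at most $8q$ sets per trial, and there are $\tO(1)$ trials. This proves the first two properties and the cost bound. For the third, fix a timed path lying in the slab.

\begin{claim}
Suppose that a subpath consists of $4q$ segments at the start of a phase. Then w.h.p.\ it consists of at most $3q$ segments at the end of the phase.
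\end{claim}

\begin{proof}
Throughout the phase, a round multiplies the label vector by a fixed min-plus matrix $\Pi$ with zero diagonal. If a segment leads from $u$ to $v$, then $\Pi(u,v)\le z(v)-z(u)$. For a vertex $v$ of the path, define
\[
A(v,i)=\{p\in W:\lo(p)+\Pi^i(p,v)\le z(v)\}.
\]
Let $u_0,\dots,u_{4q}$ be the endpoints of the segments, and put $A_i=A(u_i,2i)$. For every $v$ on the segment from $u_i$ to $u_{i+1}$,
\begin{equation}\label{eq:nest}
A_i\subseteq A(v,2i+1)\subseteq A_{i+1}.
\end{equation}
Since $u_0\in A_0$, at most $q$ of the $2q$ even indices $i<4q$ have $|A_{i+2}|>2|A_i|$. Fix any other even index $i$, and choose $j$ with $1/4<2^{-j}|A_i|\le1/2$. In a trial with this $j$, the probability that $Q\cap A_{i+2}$ is a single vertex $p$, and that $p\in A_i$, is at least
\[
|A_i|\,2^{-j}(1-2^{-j})^{2|A_i|}\ge1/16.
\]
So w.h.p.\ this happens in some trial.

Consider that trial and a vertex $v$ between $u_i$ and $u_{i+2}$. By~\eqref{eq:nest}, there is an $i'\in\{2i+1,2i+3\}$ with $Q\cap A(v,i')=\{p\}$. After round $i'$, the label of $v$ is therefore at most $z(v)<\hi(v)$, and its witness must be $p$. Hence both segments lie in $C_p$, and they merge into one. At least $q$ disjoint pairs of segments merge in this way.
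\end{proof}

The path starts with fewer than $N$ segments, namely its edges. While it has $k\ge4q$ segments, a phase removes at least $q\lfloor k/(4q)\rfloor\ge k/8$ of them. After $O(q)$ phases, fewer than $4q$ remain.
\end{proof}

\section{Searching with Landmark Tables}\label{sec:tables}

For $\lambda$ a power of two, a \emph{$\lambda$-table} for $H$ consists of $\Theta(q)$ independent lists of $\lambda$ independent uniform vertices, together with the distances to and from every listed vertex. A table for $H$ is also a table for its reversal.

\begin{lemma}\label{lem:search}
Given a $\lambda$-table for $H$ and an input $x$ that is independent of the table, we can solve $(H,x)$ w.h.p.\ with $\tO(1)$ consecutive $\lambda$-batches. The further work is $\tO(M+\lambda N)$, and the further span is $\tO(1)$.
\end{lemma}

\begin{proof}
Assume that $x$ is finite, and put $\bar d=\min\{d,K\}$ for some $K>\max x-\min x$. Then $\bar d$ satisfies the triangle inequality, and $\delta(v)\le\delta(u)+\bar d(u,v)$, with strict inequality if $\bar d(u,v)=K$. Write $\lambda=2^J$. The algorithm is as follows.
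\begin{enumerate}
\item \textbf{Bounds.} Let $P$ be the first list. Use the table to compute $\delta(p)$ for each $p\in P$, and set
\[
U(v)=\min_{p\in P}\bigl(\delta(p)+\bar d(p,v)\bigr),\qquad
L(v)=\max_{p\in P}\bigl(\delta(p)-\bar d(v,p)\bigr).
\]
Thus $L\le\delta\le U$.
\item \textbf{Thresholds.} For $1\le j\le J$, let $Q$ consist of the first $2^j$ vertices of another list, and set
\[
f_j(v)=\max_{p\in Q}\bigl(U(p)-\bar d(v,p)\bigr),\qquad
h_j(v)=\min_{p\in Q}\bigl(L(p)+\bar d(p,v)\bigr),
\]
and $W_{j-1}=\{v:h_j(v)<f_j(v)\}$. For each $j$, use the list that minimizes $|W_{j-1}|$. Also set $f_0=L$, $h_0=U$, and $W_J=V(H)$.
\item \textbf{Regions.} Apply Lemma~\ref{lem:cover} to the slabs $(W_j,f_j,U)$ and $(W_j,L,h_j)$ for $0\le j\le J$. Let $\mathcal C$ be the union of the resulting families.
\item \textbf{Search.} Give each $v$ the label $\min\{x(v),\min_{p\in P}(\delta(p)+d(p,v))\}$, and perform $O(q^2)$ rounds with $\mathcal C$.
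\end{enumerate}

\begin{claim}\label{claim:thin}
W.h.p., for every $j$, the slab $(W_j,f_j,U)$ has out-width $R_j=O(Nq/2^j)$, the slab $(W_j,L,h_j)$ has in-width $R_j$, and $|W_j|=O(2^jNq/\lambda)$.
\end{claim}

\begin{proof}
The widths are trivial for $j=0$. For $j\ge1$, condition on $P$ and fix $u$. The minimum of $\bar d(u,\cdot)-U(\cdot)$ over $Q$ is $-f_j(u)$. By~\eqref{eq:sample}, at most $R_j$ vertices $v$ satisfy $f_j(u)+\bar d(u,v)<U(v)$. Since $d\ge\bar d$, this bounds the out-width. The in-width is symmetric.

For the sizes, consider the two sets of pairs
\[
E_U=\{(u,v):\delta(u)+\bar d(u,v)<U(v)\},\qquad
E_L=\{(u,v):L(u)+\bar d(u,v)<\delta(v)\}.
\]
The function $\delta$ is independent of $P$. Applying~\eqref{eq:sample} to $P$ shows that each $v$ ends $O(Nq/\lambda)$ pairs of $E_U$, and that each $u$ starts $O(Nq/\lambda)$ pairs of $E_L$. Both sets therefore have size $O(N^2q/\lambda)$.

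If $v\in W_{j-1}$, then $\delta(v)<f_j(v)$ or $h_j(v)<\delta(v)$. So some $p\in Q$ has $(v,p)\in E_U$ or $(p,v)\in E_L$. Given $P$, each list thus yields
\[
\mathbb E|W_{j-1}|\le2^j(|E_U|+|E_L|)/N=O(2^jNq/\lambda).
\]
By Markov's inequality, the best of $\Theta(q)$ lists is within twice this bound w.h.p. The bound for $W_J$ is trivial.
\end{proof}

The regions of the $j$th pair of slabs satisfy $\sum|C|^2=\tO(|W_j|R_j)=\tO(N^2/\lambda)$. Hence every round in Steps 3 and 4 is a $\lambda$-batch. The rest of the algorithm consists of table lookups, sorting, and edge scans, within the stated cost.

It remains to prove correctness. If $\delta(v)=U(v)$, then the initial label of $v$ is already correct. Otherwise, fix a simple path that realizes $\delta(v)$. Along it, $\delta-\phi$ is nondecreasing for every feasible $\phi$. The functions $L$, $U$, $f_j$, and $h_j$ are all feasible. In particular, $\delta<U$ on the whole path.

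Time the path by $z=\delta+\xi$, where $\xi>0$ is so small that $L<z<U$ and $z$ never equals any $f_j$ or $h_j$. Each of $z-f_j$ and $z-h_j$ changes sign at most once. So the path splits into $O(q)$ pieces, joined by single edges, on each of which all these signs are constant.

For one piece, let $j$ be the largest index such that $z>f_j$ or $z<h_j$. The index $0$ qualifies, so $j$ exists. If $j<J$, then $h_{j+1}<z<f_{j+1}$ on the piece, so its vertices belong to $W_j$. This is also true if $j=J$. The piece therefore lies in $(W_j,f_j,U)$ or in $(W_j,L,h_j)$. By Lemma~\ref{lem:cover}, it consists of $O(q)$ segments. The whole path has $O(q^2)$ segments, and Step 4 finds $\delta(v)$.
\end{proof}

Small tables can now be used to build larger ones.

\begin{lemma}\label{lem:build}
A $\lambda$-table for $H$ can be built w.h.p.\ in $\tO(1)$ stages. Each stage runs $\tO(k)$ many $k$-batches in parallel, for some $k\le\lambda$. The further work is $\tO(\lambda M+\lambda^2N)$, and the further span is $\tO(1)$.
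\end{lemma}

\begin{proof}
A $1$-table requires $O(q)$ instances on $H$ and its reversal, each of which is a $1$-batch. Given a $k$-table, sample fresh lists of length $2k$. Compute their $O(kq)$ distance vectors in parallel by Lemma~\ref{lem:search}. Repeat until $k=\lambda$.
\end{proof}

\section{Scheduling the Sweep}\label{sec:schedule}

We next cut an $N$-vertex graph $G$ into parts whose tables can be built ahead of time. Let $B_0$ and $B$ be powers of two with $8\le B_0$ and $B_0^4\le B\le N$. We may take $N$ to be a power of two by adding isolated vertices. A \emph{part of rank $\beta$}, where $\beta\in[B_0,B]$, is a set of at most $N/\beta$ vertices.

\begin{lemma}\label{lem:schedule}
If $G$ has no cycle of weight zero, then we can solve $(G,x)$ by relaxing a sequence of parts, with the following guarantees.
\begin{enumerate}
\item \textbf{Size Bound.} The ranks of the relaxed parts satisfy $\sum1/\beta=O(1)$.
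\item \textbf{Advance Notice.} Every part is announced before it is relaxed. There are $O(B_0^2)$ announcements, and all but the first contain only parts of rank $B$. The announced parts satisfy $\sum1/\beta=O(q)$.
\item \textbf{Overhead.} Apart from the relaxations, the algorithm makes $\tO(B)$ integer calls, and uses $\tO(B(N+M))$ work and $\tO(B)$ span.
\end{enumerate}
If $G$ is an ordered DAG, no integer calls are made.
\end{lemma}

For an ordered DAG, announce $B$ consecutive intervals of the order and relax them in turn. The rest of this section handles general graphs.

A \emph{$\tau$-component} is a strong component of the subgraph of edges of weight at most $\tau$. As $\tau$ varies, these \emph{components} form a laminar family, and the $0$-components are single vertices. Distances inside a $\tau$-component are at most $N\tau$.

Call a procedure a \emph{substitute} for relaxing $Y$ if it produces valid labels that are no larger than those produced by relaxing $Y$. By monotonicity, any relaxation in a sequence may be replaced by a substitute. We start by splitting one component.

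\begin{lemma}\label{lem:split}
Let $X$ be a $\tau$-component with $\tau>0$, and let $\gamma\in(0,1)$. Given the current labels, $\tO(1/\gamma)$ integer calls suffice to find a partition $Y_1,\dots,Y_k$ of $X$ and components $X_1,\dots,X_k$ such that the following holds.
\begin{enumerate}
\item \textbf{Size Bound.} $Y_i\subseteq X_i\subseteq X$ and $|X_i|\le(1+\gamma)|Y_i|$.
\item \textbf{Progress.} Each $X_i$ is a $\tau'$-component for some $\tau'<\tau/N$.
\item \textbf{Ordering.} Scanning the edges that enter $X$ and then relaxing $X_1,\dots,X_k$ in order is a substitute for relaxing $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Scan the entering edges. Let $\delta_X$ be the solution of $(G[X],\ell)$, and fix a shortest path forest for it. Let $\Gamma$ be the smallest power of two above $10N^2$. Put $\tau_i=\tau/\Gamma^i$ and $I=\lceil\log_{1+\gamma}N\rceil+1$.

After shifting the smallest label to zero, all values of $\delta_X$ are below $N\tau$. So we can cap the labels and weights at $N\tau$ and round them to multiples of $\tau_{I+1}$. The resulting integers have $\tO(1/\gamma)$ bits, which are found by doubling and comparing. Lemma~\ref{lem:known}(1) then gives estimates $\tilde\delta$ with $|\tilde\delta-\delta_X|\le N\tau_{I+1}$.

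To \emph{refine} a set $Z$ at level $i\le I$, do the following.
\begin{enumerate}
\item Sort $Z$ by $\tilde\delta$, and cut it into clusters at every gap larger than $\tau_i/(2N)$.
\item Intersect each cluster with the $\tau_i$-components, and list the resulting pieces in a topological order of those components.
\item Call a piece $Y$ \emph{final} if its $\tau_i$-component has at most $(1+\gamma)|Y|$ vertices. Replace every other piece by its refinement at level $i+1$.
\end{enumerate}
We refine $X$ at level $1$, and output the final pieces in order, with their components. Each level needs one topological order, supplied by Lemma~\ref{lem:known}(2).

To see that the process stops, note that $\tilde\delta$ varies by at most $3N\tau_{i+1}<\tau_i/(2N)$ on a $\tau_{i+1}$-component. Refinement at level $i$ therefore never separates such a component. By induction, every level-$i$ piece is a union of $\tau_{i+1}$-components. If the piece is not final, the components of its subpieces lie inside it. They are thus smaller than its own component by a factor of $1+\gamma$, and all pieces are final by level $I$. The first two properties follow.

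For the third, consider a forest edge $(u,v)$ inside a set refined at level $i$. Since $\tilde\delta(v)\ge\tilde\delta(u)-2N\tau_{I+1}$, the edge cannot lead to an earlier cluster. If both endpoints lie in one cluster, then
\[
w(u,v)=\delta_X(v)-\delta_X(u)\le\tau_i/2+2N\tau_{I+1}\le\tau_i,
\]
so the edge respects the topological order. Hence no forest edge leads from a later final piece to an earlier one. By induction on $i$, the labels on $Y_i$ are at most $\delta_X$ once $X_i$ has been relaxed.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:schedule}]
We first compute the laminar family, by the method of~\cite{Tar}. For every edge inside a strong component, we binary search over the sorted weights for the least $\tau$ at which its endpoints share a $\tau$-component. The edges whose answer is known to lie in $(\tau',\tau'']$ form one subproblem, in which the $\tau'$-components are contracted. One strong component computation, at the median weight, splits this subproblem in two.

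Every vertex of a subproblem takes part in a merge within its range, and there are fewer than $N$ merges overall. So the subproblems of one step have $O(N)$ vertices and at most $M$ edges together. By Lemma~\ref{lem:known}(2), $\tO(1)$ integer calls give the whole family.

Use an Euler tour to arrange the vertices so that every component is an interval, with its largest child last. For each power of two $\beta\in[B_0,B]$, announce with rank $\beta$ the intervals of length $N/\beta$ that start at multiples of $N/(2\beta)$. Put $\gamma=1/(8B_0)$ and $\sigma=\gamma N$. Any interval of $k\le2\sigma$ vertices is contained in an announced part whose rank satisfies
\begin{equation}\label{eq:fit}
N/\beta\le\max\{4k,N/B\}.
\end{equation}
Whenever we need to relax such an interval, we relax that part as a substitute.

Call a component \emph{giant} if it has more than $2\sigma$ vertices, and \emph{tiny} if it has at most $N/(2B)$. We \emph{process a list} of components as follows. Greedily merge each run of consecutive tiny entries into groups of total size at most $N/B$, and announce all these groups with rank $B$. Then go through the list in order. Relax each group and each remaining non-giant entry, and handle each giant entry $X$ by these steps.
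\begin{enumerate}
\item Let $X$ be a $\tau_X$-component. Find the least $\tau\le\tau_X$ such that some $\tau$-component $C\subseteq X$ has $|X\setminus C|\le\sigma$. Since $|C|>1$, we have $\tau>0$. Put $A=X\setminus C$, and let $C^+$ be the $\min\{N\tau,\tau_X\}$-component that contains $C$.
\item Scan the edges entering $X$, and relax $A$. This set is an interval because $|C|>|X|/2$.
\item Apply Lemma~\ref{lem:split} to $C^+$, and process the resulting list.
\item Relax $A$ again.
\end{enumerate}
The algorithm sets $\ell=x$ and processes the strong components of $G$ in topological order.

For correctness, consider a shortest path of $G[X]$ that meets $C$. The portion between its first and last vertices in $C$ has length at most $N\tau$. It can be closed into a cycle through $C$, so it lies in $C^+$. The portions before and after it lie in $A$. Steps 2--4 are therefore a substitute for relaxing $X$, by induction on $|X|$. It follows that the final labels equal $\delta$.

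We turn to the bounds. Every component listed in Step 3 has threshold below $\tau$. So it lies inside $C$ or inside $A$, and it has fewer than $|X|-\sigma$ vertices. The recursion thus has depth at most $1/\gamma$. The giant entries at any one depth have total size at most $(1+\gamma)^{1/\gamma}N\le eN$. Hence there are $O(B_0^2)$ giant entries and lists in all. With Lemma~\ref{lem:split}, this gives $\tO(B_0^3)$ integer calls, and arithmetic overhead within the stated bound.

Let $T(X)$ be the total size of the sets $A$ and the non-giant entries met while handling $X$, with $T(X)=|X|$ if $X$ is not giant. We claim that $T(X)\le3(1+\gamma)^j|X|$ when $|X|\le j\sigma$. Indeed, for giant $X$, induction gives
\[
T(X)\le2|A|+(1+\gamma)|A|+3(1+\gamma)^{j-1}(1+\gamma)|C|\le3(1+\gamma)^j|X|.
\]
So these sets have total size $O(N)$. In particular, $O(B)$ entries are not tiny, and there are $O(B)$ runs of tiny entries. Every group but the last in its run has total size at least $N/(2B)$, so there are $O(B)$ groups. Finally, by~\eqref{eq:fit}, the other relaxed parts satisfy $\sum N/\beta=O(N)+O(B_0^2)\cdot N/B=O(N)$. This proves the first two guarantees.
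\end{proof}

\section{Integer Weights}\label{sec:integer}

We now reduce integer calls to ordered DAGs. A reduction of this kind is due to Haeupler, Jiang, and Saranurak~\cite{HJS}. We need to control the number of \emph{vertices} in each DAG as well as the number of edges, so we prove a version of it. The construction follows theirs, and it uses the light and heavy balls of~\cite{BNW}.

We will use a standard \emph{degree reduction}. Spread the in-edges and out-edges of each vertex along a zero-weight path, with the in-edges first. This gives $O(n)$ vertices and maximum degree $O(m/n)$. It preserves distances and acyclicity, and it creates no zero-weight cycle.

\begin{lemma}\label{lem:integer}
For any constant $\epsilon>0$, an integer call on $n$ vertices and $m\ge n$ edges reduces w.h.p.\ to $\tO(n^\epsilon)$ instances on ordered DAGs. Each DAG has $\tO(n^{1+\epsilon})$ vertices and $\tO(n^\epsilon m)$ edges. The further work is $\tO(n^{2\epsilon}m)$, and the further span is $\tO(n^\epsilon)$.
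\end{lemma}

\begin{proof}
By Lemma~\ref{lem:known}(3), it suffices to compute $(1+O(q^{-3}))$-approximate distances for positive weights. Reduce the degree to $\Delta=O(m/n)$, giving the new edges weight $1$ and multiplying the old weights by $n^2$. The resulting error is negligible.

An \emph{$r$-projection} of $G$ with stretch $\kappa$ is an ordered DAG with an entry and an exit for every vertex of $G$. Its distance from the entry of $u$ to the exit of $v$ must be at least $d_G(u,v)$, and at most $\kappa d_G(u,v)$ whenever $d_G(u,v)\le r$. Projections can be joined in series or in parallel by zero-weight edges. The \emph{edge layer} $E$ has a copy of each edge $(u,v)$ from the entry of $u$ to the exit of $v$, and a zero-weight edge from each entry to its own exit.

Put $\theta=n^\epsilon$. We recursively construct an $\infty$-projection of an $N$-vertex graph $G$. If $N\le\theta$, take $N$ edge layers in series. Otherwise, start from $D_1=E$ and obtain a $2r$-projection $D_{2r}$ from $D_r$, doubling $O(q)$ times. We maintain that every stretch is $1+O(q^{-3})$.

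The series $D_r,E,D_r,E,D_r$ is a $3r$-projection. Let $\tilde d$ be its distance function. One DAG instance computes $\tilde d(T,\cdot)$ or $\tilde d(\cdot,T)$ for any set $T$. Put $\mu=r/q^6$, $\rho=2q\mu$, and $R=(q+1)\rho=O(r/q^4)$.

\begin{claim}\label{claim:cover}
With $\tO(\theta)$ DAG instances, we can find w.h.p.\ a family of $\tO(\theta)$ \emph{cores} and a sequence of $\tO(\theta)$ sets $X_i$ such that the following holds.
\begin{enumerate}
\item Any two vertices of a core are within distance $2R$ in both directions.
\item $|X_i|\le N/\theta$ and $\sum|X_i|=O(N)$.
\item A path of length at most $\mu$ that avoids the cores splits into subpaths, joined by single edges, that lie in sets $X_i$ of increasing index.
\end{enumerate}
\end{claim}

\begin{proof}
Start with the sequence consisting of $V(G)$, and repeatedly replace a member $X$ with $|X|>N/\theta$. Write $\mathrm{Ball}(T,t)=\{v\in X:\tilde d(T,v)\le t\}$. Using $O(q)$ random vertices of $X$, classify each $v\in X$ as \emph{out-heavy} or \emph{out-light}. By a Chernoff bound, we can ensure that $|\mathrm{Ball}(v,R)|>|X|/2$ in the first case and $|\mathrm{Ball}(v,R)|\le0.8|X|$ in the second. Define \emph{in-heavy} and \emph{in-light} symmetrically.

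If at least a third of $X$ is heavy in both directions, remove those vertices from $X$ as a core. The out-ball of any one meets the in-ball of any other, which gives the first property.

Otherwise, by symmetry, assume that the set $T_0$ of out-light vertices has size at least $|X|/3$. We maintain $|\mathrm{Ball}(T_i,i\rho)|\ge|X|/3$. If $|\mathrm{Ball}(T_i,(i+1)\rho)|>0.8|X|$, split $T_i$ into halves and let $T_{i+1}$ be a half that preserves the invariant. If not, stop. A single out-light vertex forces a stop, so we stop at some $i\le q$.

Among the values $t=i\rho+2j\mu$ with $0\le j<q$, choose one for which $\mathrm{Ball}(T_i,t+2\mu)\setminus\mathrm{Ball}(T_i,t)$ has at most $|X|/q$ vertices. Replace $X$ by $X\setminus\mathrm{Ball}(T_i,t)$, followed by $\mathrm{Ball}(T_i,t+2\mu)$. (For in-balls, the order is reversed.) Once a path in $X$ of length at most $\mu$ enters the smaller ball, it stays in the larger one, because $(1+O(q^{-3}))(t+\mu)\le t+2\mu$. This gives the third property.

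Each replacement produces sets of size at most $0.8|X|$ and total size at most $(1+1/q)|X|$. There are therefore $O(q)$ generations, each of total size $O(N)$, and $\tO(\theta)$ replacements.
\end{proof}

Let $D_{2r}$ consist of three DAGs in parallel.
\begin{enumerate}
\item \textbf{Short Paths.} The projection $D_r$.
\item \textbf{Paths Through Cores.} One middle vertex $c$ from each core. It has an edge of weight $\tilde d(u,c)$ from each entry $u$, and an edge of weight $\tilde d(c,v)$ to each exit $v$, whenever these weights are finite.
\item \textbf{Other Paths.} A series of $O(q^6)$ copies of $P_1,E,P_2,E,\dots$. Here $P_i$ is the recursive $\infty$-projection of $G[X_i]$, with zero-weight edges carrying the other vertices past it.
\end{enumerate}
None of these underestimates a distance. Consider a shortest path of length in $(r,2r]$. If it meets a core, the detour through $c$ adds at most $4R$. The second DAG then loses only a factor $1+O(q^{-4})$ over the stretch of $D_r$. Otherwise, the path splits into $O(q^6)$ subpaths of length at most $\mu$, joined by single edges. The third DAG then preserves it with the stretch of the $P_i$. Over $O(q)$ doublings and $O(1/\epsilon)$ levels of recursion, the stretch stays $1+O(q^{-3})$.

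Each level of recursion multiplies the total size of the subgraphs by $\tO(1)$. An $N$-vertex subgraph contributes $\tO(\theta N)$ vertices and $\tO(\theta\Delta N)$ edges of its own. Subgraphs on the same level run in lockstep, and we solve their DAG instances together on the disjoint union. This gives the stated bounds.
\end{proof}

\section{Putting It All Together}\label{sec:final}

For $\eta\ge0$, define $g(\nu,\eta)=(\sqrt\nu-\sqrt\eta)^2$ if $\nu\ge\eta$, and $g(\nu,\eta)=0$ otherwise. This function is homogeneous of degree one. It is also nondecreasing and $1$-Lipschitz in $\nu$. For $n\le m\le n^2$ and $S\ge1$, put
\[
\mathcal W(n,m,S)=m\cdot2^{\,g(\log_2(n^2/m),\ \log_2S)}.
\]

\begin{theorem}\label{thm:final}
Fix $\epsilon>0$. Given $S\ge1$ and a directed graph with at most $n$ vertices, at most $m$ edges, and nonnegative real weights, a randomized parallel algorithm computes the distances and a shortest path tree from any source w.h.p. It uses $O(n^\epsilon\,\mathcal W(n,m,S))$ work and $O(n^\epsilon S)$ span, and it only adds and compares weights.
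\end{theorem}

Theorem~\ref{thm:intro} follows by taking $S=(n^2/m)^{\alpha^2}$ and letting $\epsilon$ tend to zero sufficiently slowly.

\begin{proof}
We may assume that $\epsilon$ is small, and prove the bounds with $n^{O(\epsilon)}$ in place of $n^\epsilon$. The argument below is applied twice.

We first apply it to ordered DAGs, where it makes no integer calls. Since $\mathcal W(\kappa n,\kappa^2m,S)=\kappa^2\mathcal W(n,m,S)$, Lemma~\ref{lem:integer} then gives the theorem's bounds for integer calls, for every $\epsilon>0$.

We then apply it to general graphs, using those bounds for the integer calls. In this case we first contract the strong components of the zero-weight edges, by Lemma~\ref{lem:known}(2). At the end, one integer call finds a breadth-first tree of the tight edges, which is a shortest path tree.

In both cases, reduce the maximum degree to $\Delta=O(m/n)$, and let $n$ denote the new number of vertices. Put $B=n^{\epsilon^7}$ and $B_0=B^\epsilon$. We ignore rounding to powers of two, which costs constant factors at each level of recursion.

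An instance with $N\le n^\epsilon$ vertices is solved by Bellman--Ford. A larger instance is solved by the following \emph{step}, which has a parameter $a\in[\epsilon,1]$.
\begin{enumerate}
\item \textbf{Schedule.} Run the algorithm of Lemma~\ref{lem:schedule}.
\item \textbf{Tables.} At each announcement, use Lemma~\ref{lem:build} to build tables for all announced parts in parallel. A part of rank $\beta$ gets $\lambda=\beta^{1/a-1}$.
\item \textbf{Sweep.} Relax each scheduled part using its table and Lemma~\ref{lem:search}.
\end{enumerate}
All batches are solved recursively, with fresh randomness. The result of an exact relaxation does not depend on the table used to compute it. So the inputs in Step 3 are independent of the tables, as Lemma~\ref{lem:search} requires. Recursive instances are induced subgraphs or their reversals, so they inherit the degree bound, the absence of zero-weight cycles, and any topological order.

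Every recursive instance has at most $N/B_0$ vertices. The recursion thus has constant depth $O(\epsilon^{-8})$, and we may lose a polylogarithmic factor at each level of the inductions below. Since $\lambda\le n^{\epsilon^6}$, the nonrecursive cost of a step is $\tO(n^\epsilon)$ integer calls, $\tO(n^\epsilon(N+M))$ work, and $\tO(n^\epsilon)$ span.

We start with a bound that serves as the base case for the main recursion.

\begin{claim}\label{claim:dense}
An $N$-vertex instance can be solved with $\tO(n^{2\epsilon}N^2)$ work and $\tO(n^{2\epsilon}N^{2\epsilon})$ span.
\end{claim}

\begin{proof}
Use $a=\epsilon$ in every step, and run the integer calls with $S=1$. Since $\mathcal W(N,N^2,1)=N^2$, the nonrecursive cost is within the bounds, as is the cost of Bellman--Ford.

By induction, a $k$-batch on a part of rank $\beta$ takes $\tO(n^{2\epsilon}(N/\beta)^2/k)$ work. Building the part's table or relaxing the part therefore takes $\tO(n^{2\epsilon}(N/\beta)^2)$ work. Summing over the parts gives the work bound.

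The tables of the first announcement take $\tO(n^{2\epsilon}N^{2\epsilon})$ span. The later announcements together take $\tO(B_0^2\,n^{2\epsilon}(N/B)^{2\epsilon})$, which is the same. In the sweep, every set in a $\lambda$-batch has
\[
\tO\bigl(N/(\beta\sqrt\lambda)\bigr)\le\tO\bigl(N/\beta^{1/(2\epsilon)}\bigr)
\]
vertices. So a relaxation has span $\tO(n^{2\epsilon}N^{2\epsilon}/\beta)$, and these bounds sum correctly because $\sum1/\beta=O(1)$.
\end{proof}

The next claim shows that both branches of a step stay within the budget $g$.

\begin{claim}\label{claim:budget}
Let $\epsilon^2\le\eta\le\nu\le1$, $a=\sqrt{\eta/\nu}$, and $0\le b\le\epsilon^7$. Then
\begin{align}
(1/a-1)b+g(\nu-b/a,\eta)&\le g(\nu,\eta)+\epsilon b,\label{eq:tables}\\
g(\nu-b/a,\eta-b)&\le g(\nu,\eta)+\epsilon b.\label{eq:sweep}
\end{align}
\end{claim}

\begin{proof}
The function $(\sqrt\nu-\sqrt\eta)^2$ is an upper bound on $g$ and equals it at the given point. Its partial derivatives there are $1-a$ and $1-1/a$. The first-order terms on the two left-hand sides are
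\[
(1/a-1)b-(1-a)b/a=0\qquad\text{and}\qquad-(1-a)b/a-(1-1/a)b=0.
\]
Its second derivatives are $O(\epsilon^{-3})$ on $[\epsilon^2/2,1]^2$, and $a\ge\epsilon$. So the Taylor remainder is $O(\epsilon^{-3}(b/\epsilon)^2)=O(\epsilon^2b)$, which is at most $\epsilon b$.
\end{proof}

\begin{claim}\label{claim:main}
For any $\eta\ge0$, an $N$-vertex instance with $\nu=\log_n(N/\Delta)$ can be solved with
\[
\tO\bigl(n^{4\epsilon}\Delta N^{1+\epsilon}\,n^{g(\nu,\eta)}\bigr)\ \text{ work}\qquad\text{and}\qquad\tO\bigl(n^{4\epsilon}N^{2\epsilon}\,n^\eta\bigr)\ \text{ span}.
\]
\end{claim}

\begin{proof}
The case $N\le n^\epsilon$ is immediate. If $\min\{\nu,\eta\}\le\epsilon^2$, then $\nu\le g(\nu,\eta)+2\epsilon$. Since $N^2=\Delta Nn^\nu$, Claim~\ref{claim:dense} suffices in this case.

Otherwise, replace $\eta$ by $\min\{\eta,\nu\}$ and perform a step with $a=\sqrt{\eta/\nu}$. Run its integer calls with $S=n^\eta$. As $\mathcal W(N,\Delta N,n^\eta)=\Delta Nn^{g(\nu,\eta)}$, the nonrecursive cost is within the bounds.

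Consider a part of rank $\beta=n^b$. Solve the batches for its table with parameter $\eta$, and those for its relaxation with parameter $\eta-b$. Put $R=N/(\beta\lambda)$, so that $\log_n(R/\Delta)=\nu-b/a$. Since $g$ is nondecreasing and $1$-Lipschitz in its first argument, every set $C$ satisfies
\[
n^{g(\log_n(|C|/\Delta),\,\eta')}\le\bigl(1+|C|/R\bigr)\,n^{g(\nu-b/a,\,\eta')}
\]
for any $\eta'$. For a $k$-batch on the part, with $k\le\lambda$,
\[
\sum_C|C|\bigl(1+|C|/R\bigr)=\tO\Bigl(\frac N\beta+\frac{(N/\beta)^2}{kR}\Bigr)=\tO\Bigl(\frac N\beta\cdot\frac\lambda k\Bigr).
\]
Also $|C|^\epsilon\le N^\epsilon n^{-\epsilon b}$. By induction, such a batch with parameter $\eta'$ takes work
\[
\tO\Bigl(\frac{n^{4\epsilon}\Delta N^{1+\epsilon}}{\beta}\cdot\frac\lambda k\cdot n^{g(\nu-b/a,\,\eta')-\epsilon b}\Bigr).
\]
A stage of the table construction runs $\tO(k)$ of these with $\eta'=\eta$, and $\lambda=n^{(1/a-1)b}$. A relaxation runs $\tO(1)$ of them with $k=\lambda$ and $\eta'=\eta-b$. By~\eqref{eq:tables} and~\eqref{eq:sweep} respectively, each costs $\tO(n^{4\epsilon}\Delta N^{1+\epsilon}n^{g(\nu,\eta)}/\beta)$ work. Summing over all announced and relaxed parts gives the work bound.

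The tables of the first announcement take $\tO(n^{4\epsilon+\eta}N^{2\epsilon})$ span. The later announcements together take $\tO(B_0^2\,n^{4\epsilon+\eta}(N/B)^{2\epsilon})$, which is the same. A relaxation has span $\tO(n^{4\epsilon+\eta}N^{2\epsilon}/\beta)$ because its parameter is $\eta-b$. Since $\sum1/\beta=O(1)$, the span bound follows.
\end{proof}

Applying Claim~\ref{claim:main} with $N=n$ and $\eta=\log_nS$ proves the theorem.
\end{proof}

\end{document}
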